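# CLOSED UNIVERSES WITH NON-ABELIAN SYMMETRY RECOLLAPSE

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**: The closed-universe recollapse conjecture predicts a finite lifetime for spacetimes with ordinary matter and Cauchy surfaces such as $S^3$ or $S^2\times S^1$. We prove it, in every dimension $n+1\geq4$, for all spatially compact, globally hyperbolic spacetimes with a compact, connected, non-abelian group of isometries. The spacetime need not be homogeneous, and the action may have fixed points. The only other hypothesis is that the Ricci curvature in timelike directions normal to the orbits of an $SU(2)$ action is non-negative and dominates $\beta$ times the Ricci curvature along these orbits. If $\beta\geq\beta_n=(\sqrt{n-1}-1)/(\sqrt{n-1}+1)$, then the spacetime has finite volume and its timelike curves have bounded length. This covers vacuum, all matter with dominant energy and non-negative mean pressure, and eleven-dimensional supergravity. For each $\beta<\beta_n$ there are universes which expand forever. The proof reduces the Einstein equations to a deflection problem for a point moving in a plane under an exponential force.

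## I. INTRODUCTION

The subject of this paper is the Einstein equation
$$
{\rm Ric}-\tfrac12Rg={\cal T}\tag{1.1}
$$
for a smooth, connected, time-oriented Lorentzian manifold $(M,g)$ of dimension $n+1\geq4$ and signature $(-,+,\dots,+)$. We call $(M,g)$ a *closed universe* if it is globally hyperbolic with compact Cauchy surfaces. Its *lifetime* is the supremum of the lengths of its timelike curves.

An observer with unit timelike velocity $T$ measures the energy density $\varrho={\cal T}(T,T)$ and the mean pressure $\bar p=\frac1n{\rm tr}_{T^\perp}{\cal T}$. We speak of *ordinary matter* if
$$
|{\cal T}(e,e)|\leq\varrho\qquad{\rm and}\qquad\bar p\geq0\tag{1.2}
$$
for all $T$ and all unit vectors $e\perp T$. The first inequality follows from the dominant energy condition.

The closed-universe recollapse conjecture [2, 3], in the finite-lifetime form studied in [7, 8, 15, 16], says that a closed universe with Cauchy surface $S^3$ or $S^2\times S^1$ and reasonable matter cannot last forever. What distinguishes these topologies is that they admit positive scalar curvature. By Lawson and Yau [14], so does every closed manifold with a non-trivial action of $SU(2)$, in any dimension.

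For $n=3$ there are two kinds of $SU(2)$ symmetry, and they have been treated by different methods. Lin and Wald [15, 16] proved the conjecture for the homogeneous Bianchi IX universes with dominant energy and non-negative mean pressure. Burnett [7, 8] proved it in spherical symmetry, with an explicit bound, assuming dominant energy and that *every* pressure is non-negative; see also [9]. That assumption already fails for a radial electric field. Calogero and Heinzle [10] showed that the strong energy condition alone is insufficient. To our knowledge the spherically symmetric case has remained open under (1.2), and so has the problem for general $SU(2)$-symmetric universes with $n\geq4$, even in vacuum.

We settle these cases together. Let $SU(2)$ act non-trivially on $(M,g)$ by isometries, with generating Killing fields normalized by
$$
[X_1,X_2]=X_3,\qquad[X_2,X_3]=X_1,\qquad[X_3,X_1]=X_2.\tag{1.3}
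$$
The orbits are automatically spacelike, see Lemma 2.2. For a constant $\beta\geq0$ we consider the condition
$$
{\rm Ric}(T,T)\geq\frac\beta2\,{\rm tr}_\Pi{\rm Ric}.\tag{1.4}
$$
It is required at each point, for all unit timelike $T$ orthogonal to the orbit and all subspaces $\Pi$ of dimension $0$, $1$ or $2$ tangent to the orbit. The case $\Pi=0$ says that ${\rm Ric}(T,T)\geq0$. Hence (1.4) becomes weaker as $\beta$ decreases.

**Theorem 1.1:** *Let $(M,g)$ be a closed universe of dimension $n+1\geq4$ with a non-trivial isometric action of $SU(2)$. Suppose that (1.4) holds with*
$$
\beta=\beta_n\equiv\frac{\sqrt{n-1}-1}{\sqrt{n-1}+1}.\tag{1.5}
$$
*Then $(M,g)$ has finite volume and finite lifetime. Moreover, for every invariant smooth spacelike Cauchy surface $\Sigma$,*
$$
{\rm vol}(M)\leq C\,{\rm area}(\Sigma),\tag{1.6}
$$
*where $C$ depends only on $n$ and on upper bounds on $\Sigma$ for the norms of the $X_i$ and of the second fundamental form.*

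**Corollary 1.2:** *A closed universe whose isometry group contains a compact, connected, non-abelian subgroup has finite volume and finite lifetime in each of the following cases:*

*(a) $n\geq3$ and (1.2) holds, as it does in vacuum;*

*(b) $n=3$ and (1.2) holds with $\bar p\geq0$ relaxed to $\bar p\geq w_0\varrho$, where $w_0=(5-4\sqrt2)/3\approx-0.219$;*

*(c) $n=10$ and $g$ is the metric of a bosonic solution of eleven-dimensional supergravity.*

*Remarks*: 1. No smallness and no equations of motion for the matter are assumed, and the orbit space may have any dimension. Abelian symmetry would not suffice, as flat tori show. If a compact connected group of isometries acts transitively on a Cauchy surface, then the symmetry hypothesis of Corollary 1.2 holds unless this surface is a torus.

2. For Bianchi IX universes (1.4) involves only the observer normal to the homogeneous slices, so Theorem 1.1 contains the theorem of Lin and Wald. Since (1.4) is linear in ${\cal T}$, admissible matter fields can be superposed. An invariant massless scalar field is admissible for every $\beta$.

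3. We do not assert the existence of a maximal slice. The conjecture without symmetry remains open. $\square$

The constant (1.5) cannot be lowered in any dimension.

**Theorem 1.3:** *Let $n\geq3$ and $0\leq\beta<\beta_n$. Each of $S^2\times{\mathbb T}^{n-2}$ and $S^3\times{\mathbb T}^{n-3}$ is the Cauchy surface of an $SU(2)$-symmetric closed universe which satisfies (1.4) and the dominant and strong energy conditions, but has infinite volume and infinite lifetime.*

*Remark:* The inequality which we verify for eleven-dimensional supergravity is (1.4) with $\beta=1/2$, and this is exactly $\beta_{10}$. So Corollary 1.2(c) needs the endpoint. $\square$

Two questions in dimension $3+1$ suggest themselves.

**Open Problem 1.4:** *Does every vacuum universe with Cauchy surface $S^3$ or $S^2\times S^1$ and a $U(1)$ symmetry have finite lifetime?*

The orbits of $U(1)$ are flat, so the force which drives our proof is absent there.

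**Open Problem 1.5:** *What is the infimum of the constants which can replace $w_0$ in Corollary 1.2(b)?*

It is at least $(1-\sqrt3)/3\approx-0.244$; see the end of section 3 and compare [10].

Our formulation of one step as a deflection problem follows the work of Chanillo and Kiessling on the conformal plate buckling equation [11], which builds on [13]. They represent symmetric solutions of a nonlinear PDE system, in logarithmic variables, by a point $(\xi,\eta)$ moving in a plane, one of the equations of motion being $\ddot\eta=-\frac12e^{2\xi}$. Finite area then means that the point is deflected far enough, and this is shown by locating a turning point and deriving linear bounds beyond it. We obtain a planar motion with $\ddot\eta\leq-\frac\beta2e^{2\xi}$ for which the spacetime volume is governed by $\int e^\eta$, and we prove that the point is always turned back. For homogeneous universes a particle picture goes back to Misner [18].

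The main work is to reach such a motion without homogeneity. For this we apply Bochner's formula [5] to the fields $X_i$ and $X_i\wedge X_j$ jointly, and we follow curves which maximize a weighted proper time. Bochner's argument enters the related extinction theorem for homogeneous Ricci flows [6]. Weighted geodesics are familiar in Riemannian geometry [20, 21], as are weighted volume bounds [1]. The step from volume to lifetime is a Lorentzian version of the linear volume growth theorem of Calabi and Yau [22].

Section 2 contains the proofs of Theorem 1.1 and Corollary 1.2. In section 3 we obtain Theorem 1.3 from motions which escape the force.

## II. PROOF OF THEOREM 1.1.

Until Theorem 1.1 is proved, $\beta=\beta_n$. Thus $0<\beta<1$ and
$$
(n-2)(1-\beta)^2=4\beta.\tag{2.1}
$$

Consider a point with smooth coordinates $\xi(s),\eta(s)$, where $0\leq s<s_*\leq\infty$, whose motion obeys
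$$
\ddot\eta\leq-\frac\beta2e^{2\xi}-\dot\xi^2,\tag{2.2}
$$
$$
\ddot\eta\leq-\frac\beta2e^{2\xi}+\dot\xi\dot\eta.\tag{2.3}
$$
The force fades as $\xi\to-\infty$, so the point might conceivably escape in that direction with $\eta$ still increasing. The following deflection theorem excludes this.

**Theorem 2.1:** *Assume (2.2) and (2.3), and let $-\xi(0)$, $\eta(0)$ and $\dot\eta(0)$ be at most $C_0$, with $C_0>0$. Then there is a constant $C>0$, depending only on $C_0$ and $\beta$, such that*
$$
\eta(s)\leq C-s/C\qquad{\rm for}\quad0\leq s<s_*.\tag{2.4}
$$

*Proof of Theorem 2.1*: Put $E=e^{-\xi}\dot\eta$ and $\Lambda=1+C_0e^{C_0}$. Then $E(0)\leq\Lambda-1$, and (2.3) gives
$$
\dot E\leq-\frac\beta2e^\xi.
$$
The set where $E>-1$ is therefore an interval $[0,s_1)$, with $s_1=0$ if it is empty. On this interval $|E|\leq\Lambda$, and $E$ drops by at most $\Lambda$. Hence
$$
\int_0^{s_1}e^\xi\,{\rm d}s\leq\frac{2\Lambda}\beta.\tag{2.5}
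$$
On the same interval, (2.2) gives
$$
\dot E\leq-e^{-\xi}\dot\xi^2-\dot\xi E\leq-\frac12e^{-\xi}\dot\xi^2+\frac12\Lambda^2e^\xi.
$$
Integrating and using (2.5), we find
$$
\int_0^{s_1}e^{-\xi}\dot\xi^2\,{\rm d}s\leq2\Lambda+\frac{2\Lambda^3}\beta\leq\frac{4\Lambda^3}\beta.\tag{2.6}
$$
By (2.5), (2.6) and the Cauchy–Schwarz inequality, $\int_0^{s_1}|\dot\xi|\,{\rm d}s\leq3\Lambda^2/\beta$. So $\xi\geq-C_1$ up to time $s_1$, where $C_1=C_0+3\Lambda^2/\beta$. Now (2.5) yields $s_1\leq2\Lambda e^{C_1}/\beta$.

By (2.2), $\eta$ is concave, so $\eta\leq C_0(1+s_1)$ up to time $s_1$. If $s_1<s_*$, then $\dot\eta(s_1)=e^{\xi(s_1)}E(s_1)\leq-e^{-C_1}$, and by concavity this bound persists afterwards. In all cases,
$$
\eta(s)\leq C_0(1+s_1)-e^{-C_1}(s-s_1)\qquad{\rm for}\quad0\leq s<s_*,
$$
which implies (2.4). $\blacksquare$

We now extract such motions from the spacetime.

**Lemma 2.2:** *There is a smooth, proper, $SU(2)$-invariant function $\tau:M\to{\mathbb R}$ with timelike gradient, increasing to the future, whose level sets are Cauchy surfaces.*

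*Proof of Lemma 2.2*: By Bernal and Sánchez [4], $M$ is diffeomorphic to a product ${\mathbb R}\times\Sigma$ such that the first coordinate $\tau_0$ has past-directed timelike gradient and its level sets are Cauchy surfaces. Let $\tau$ be the average of $\tau_0$ over $SU(2)$. The group is connected and so preserves the time orientation. Hence $\nabla\tau$ is past-directed timelike.

Given $c$, the union of the orbits which meet $\{\tau_0=c\}$ is compact, so it lies in $\{\tau_0<c'\}$ for some $c'>c$. Orbits are connected, and therefore $\tau_0\geq c'$ implies $\tau>c$. The same argument applies to the past. Thus $\tau\to\pm\infty$ uniformly as $\tau_0\to\pm\infty$. It follows that $\tau$ is proper, and that every inextendible causal curve meets each of its level sets exactly once. $\blacksquare$

In particular, the $X_i$ span a spacelike subspace at each point. We fix a unit of length and define
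$$
\sigma=1+\sum_i|X_i|^2+\sum_{i<j}|X_i\wedge X_j|^2,\qquad u=\frac14\ln\sigma.\tag{2.7}
$$
The group rotates the triple $(X_i)$ by matrices in $SO(3)$. So $u\geq0$ is invariant, and it is smooth on all of $M$, including the fixed points. On a large round two-dimensional orbit, $e^u$ is approximately the radius.

On an invariant spacelike hypersurface we can write $\sigma=|Z|^2$, where
$$
Z=(1,\ X_1,\ X_2,\ X_3,\ X_1\wedge X_2,\ X_1\wedge X_3,\ X_2\wedge X_3).
$$
An endomorphism $L$ of the tangent space acts on such lists as a derivation $\hat L$. That is, $\hat L1=0$, $\hat LX=LX$, and $\hat L(X\wedge Y)=LX\wedge Y+X\wedge LY$. For symmetric $L$ we introduce the mean and the variance
$$
\mu(L)=\frac{\langle\hat LZ,Z\rangle}\sigma,\qquad V(L)=\frac{|\hat LZ|^2}\sigma-\mu(L)^2.\tag{2.8}
$$
If a decomposable multivector $Y$ spans $\Pi$, then $\langle\hat LY,Y\rangle=|Y|^2\,{\rm tr}_\Pi L$. Hence $\mu(L)$ is a convex combination of traces ${\rm tr}_\Pi L$ over subspaces of the kind admitted in (1.4).

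The next lemma supplies the exponential force.

**Lemma 2.3:** *Let $SU(2)$ act isometrically on a Riemannian manifold with metric $h$, with nowhere dense fixed point set. Then*
$$
2\Delta_hu+\mu({\rm Ric}_h)\geq e^{-2u}.\tag{2.9}
$$

*Proof of Lemma 2.3*: By continuity it suffices to work at a point $x$ which is not fixed. Its orbit $O$ has dimension $2$ or $3$, because $\mathfrak{su}(2)$ has no two-dimensional subalgebra.

Let $\gamma_{ij}=\langle X_i,X_j\rangle$. A constant rotation of the triple changes neither (1.3) nor $\sigma$ nor $\mu$, so we may assume $\gamma(x)={\rm diag}(a_1,a_2,a_3)$. Put $\lambda_i=1+\sum_{j\neq i}a_j$. For symmetric $L$, with $L_{ij}=\langle LX_i,X_j\rangle$, expansion at $x$ gives
$$
\langle\hat LZ,Z\rangle=\sum_i\lambda_iL_{ii},\qquad|\hat LZ|^2=\sum_i\lambda_i|LX_i|^2+2\sum_{i<j}\big(L_{ii}L_{jj}-L_{ij}^2\big).\tag{2.10}
$$
We have $\sigma=1+\sum_i\gamma_{ii}+\sum_{i<j}(\gamma_{ii}\gamma_{jj}-\gamma_{ij}^2)$, and Bochner's formula for a Killing field reads $\frac12\Delta_h\gamma_{ii}=|\nabla X_i|^2-{\rm Ric}_h(X_i,X_i)$. So at $x$,
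$$
\frac12\Delta_h\sigma+\sigma\mu({\rm Ric}_h)=\sum_i\lambda_i|\nabla X_i|^2+\sum_{i<j}\Big(\langle\nabla\gamma_{ii},\nabla\gamma_{jj}\rangle-|\nabla\gamma_{ij}|^2\Big).\tag{2.11}
$$

Let $e$ run through an orthonormal basis of the normal space of $O$ at $x$. Let $B_e$ be the shape operator, given by $\langle B_eY,Y'\rangle=-\langle e,\nabla_YY'\rangle$ for fields tangent to $O$, and extended by zero on the normal space. Since $\nabla X_i$ is skew, the tangential part of $\nabla_eX_i$ is $B_eX_i$. Therefore
$$
e(\gamma_{ij})=2(B_e)_{ij},\qquad|\nabla X_i|^2\geq|\nabla^OX_i|^2+2\sum_e|B_eX_i|^2,
$$
where $\nabla^O$ is the connection of $O$, and the normal-normal block of $\nabla X_i$ has been dropped.

Insert this into (2.11). The terms with derivatives along $O$ make up the right side of (2.11) for the manifold $O$ itself. As $\sigma$ is constant on $O$, their sum is $\sigma\mu({\rm Ric}_O)$. By (2.10) the remaining terms add up to $2\sum_e|\hat B_eZ|^2$. Since $e(\sigma)=2\langle\hat B_eZ,Z\rangle$, this sum is at least $|\nabla\sigma|^2/(2\sigma)$. Dividing by $\sigma$, we arrive at
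$$
2\Delta_hu+\mu({\rm Ric}_h)\geq\mu({\rm Ric}_O).\tag{2.12}
$$

It remains to estimate $\sigma\mu({\rm Ric}_O)=\sum_i\lambda_ir_i$, where $r_i={\rm Ric}_O(X_i,X_i)$. If $\dim O=2$, then $O$ is covered by a round sphere on which the $X_i$ are the standard rotation fields. After relabeling, $a_1=a_2$ is its squared radius and $a_3=0$. Then $r_1=r_2=1$ and $r_3=0$, so $\sum\lambda_ir_i=2+\sum a_i$.

If $\dim O=3$, then $O$ is covered by $SU(2)$ with a left-invariant metric, and by [17],
$$
r_1=\frac{a_1^2-(a_2-a_3)^2}{2a_2a_3}\qquad{\rm and\ cyclically}.\tag{2.13}
$$
This gives $a_2r_1+a_1r_2=a_1+a_2-a_3$ and cyclically, whence $\sum(\lambda_i-1)r_i=\sum a_i$. Also,
$$
\sum_ir_i=\frac{\sum_ia_i^3-\sum_{i\neq j}a_i^2a_j+6a_1a_2a_3}{2a_1a_2a_3}\geq\frac32,
$$
by Schur's inequality $\sum_ia_i^3+3a_1a_2a_3\geq\sum_{i\neq j}a_i^2a_j$.

In both cases $\sum\lambda_ir_i\geq1+\sum a_i\geq\sqrt\sigma$. So $\mu({\rm Ric}_O)\geq\sigma^{-1/2}=e^{-2u}$, and (2.9) follows from (2.12). $\blacksquare$

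The anisotropy of the expansion will enter our equations through a variance with an unfavorable sign. The following lemma controls it, and it is here that the value of $\beta_n$ is used.

**Lemma 2.4:** *Let $K$ be a symmetric endomorphism of an $n$-dimensional tangent space, $H={\rm tr}\,K$, and $v=\mu(K)/2$. Then*
$$
|K|^2-\beta V(K)\geq2v^2,\tag{2.14}
$$
$$
|K|^2-\beta V(K)\geq(1-\beta)Hv+\beta v^2.\tag{2.15}
$$

*Proof of Lemma 2.4*: Both inequalities are unchanged under $K\mapsto-K$, so let $v\geq0$. We claim that
$$
|K-c\,{\rm Id}|^2-\beta V(K)\geq2(v-c)^2\qquad{\rm for}\quad0\leq c\leq(1-\beta)v.\tag{2.16}
$$
Let $k_1,\dots,k_n$ be the eigenvalues of $K$. The eigenvalues of $\hat K$ are the sums $\sum_{i\in I}k_i$ with $0\leq|I|\leq2$. Write the largest as $2v+y$ and the smallest as $-z$, so that $y,z\geq0$. They are attained on disjoint, possibly empty sets $I_+$ and $I_-$, which index only positive and only negative eigenvalues, respectively. The operator $(2v+y-\hat K)(\hat K+z)$ is non-negative. Evaluating it on $Z$ gives
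$$
V(K)\leq y(2v+z).
$$
Put $m=2(v-c)$, so that $m\geq2\beta v\geq0$. Then $\sum_{I_+}(k_i-c)\geq m+y$ and $\sum_{I_-}(k_i-c)\leq-z$. Each sum has at most two terms, so
$$
|K-c\,{\rm Id}|^2\geq\frac{(m+y)^2+z^2}2\geq\frac{m^2}2+y(m+z)\geq\frac{m^2}2+\beta y(2v+z).
$$
This proves (2.16).

The choice $c=0$ gives (2.14). For $c=(1-\beta)v/2$ we have $|K-c\,{\rm Id}|^2=|K|^2-(1-\beta)Hv+nc^2$, while by (2.1),
$$
2(v-c)^2-nc^2=\Big(2\beta-\frac{(n-2)(1-\beta)^2}4\Big)v^2=\beta v^2.
$$
This gives (2.15). $\blacksquare$

Next we choose the foliation. We shall use the following standard facts about a globally hyperbolic spacetime [19, Chapters 10 and 14]. The time separation $d$ is finite and continuous. If $P$ is a compact submanifold of a spacelike Cauchy surface, then every point of $I^\pm(P)$ is joined to $P$ by a longest causal curve. This curve is a timelike geodesic normal to $P$, with no focal point before its endpoint.

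Let $\Sigma$ be an invariant smooth spacelike Cauchy surface; one exists by Lemma 2.2. Set
$$
N=e^{-\beta u},\qquad\tilde g=N^{-2}g.\tag{2.17}
$$
The metric $\tilde g$ is smooth and invariant, and it has the same Cauchy surfaces as $g$. Let $r\mapsto\Phi(r,x)$ be the future-directed unit speed $\tilde g$-geodesic normal to $\Sigma$ at $x$. Let ${\cal D}$ be the set of those $(r,x)\in[0,\infty)\times\Sigma$ for which $\Phi$ is defined and has invertible differential at every point of $[0,r]\times\{x\}$. This set is relatively open and invariant, and $\Phi$ is equivariant. By the Gauss lemma,
$$
\Phi^*g=-N^2{\rm d}r^2+h_r\qquad{\rm on}\quad{\cal D},\tag{2.18}
$$
with Riemannian metrics $h_r$ on the leaves $r={\rm const}$.

On ${\cal D}$ the fields $X_i$ are tangent to the leaves, independent of $r$, and Killing for each $h_r$. Their common zero set is nowhere dense in each leaf. Indeed, if the group fixed an open subset of $\Sigma$, it would fix an open subset of $M$ and hence act trivially.

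Let a prime denote $N^{-1}\partial_r$, the derivative with respect to $g$-proper time. Let $K$ be the shape operator of the leaves, so that $h'=2h(K\cdot,\cdot)$, and let $H={\rm tr}\,K$. Let $J$ be the ratio of the area elements of $h_r$ and $h_0$, so that $J'=HJ$. For fixed $x\in\Sigma$ define
$$
s=\int_0^rN^2\,{\rm d}r,\qquad\xi=-(1-\beta)u,\qquad\eta=\ln J+\beta u.\tag{2.19}
$$

**Proposition 2.5:** *For each $x\in\Sigma$, the functions $\xi(s),\eta(s)$ satisfy (2.2) and (2.3).*

*Proof of Proposition 2.5*: Let $T=N^{-1}\partial_r$, and let ${\rm Ric}^\top$ be the restriction of the spacetime Ricci tensor to a leaf, viewed as an endomorphism. The standard evolution equations for the metric (2.18) are
$$
K'=-HK-{\rm Ric}_h+N^{-1}\nabla^2N+{\rm Ric}^\top,\tag{2.20}
$$
$$
H'=-|K|^2-{\rm Ric}(T,T)+N^{-1}\Delta_hN,\tag{2.21}
$$
where $\nabla$ refers to the leaves.

Since $Z$ is independent of $r$, we have $\sigma'=2\langle\hat KZ,Z\rangle$ and $\sigma''=4|\hat KZ|^2+2\langle\widehat{K'}Z,Z\rangle$. Hence
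$$
u'=\frac12\mu(K),\qquad u''=V(K)+\frac12\mu(K').\tag{2.22}
$$
As $N$ is invariant, $[X_i,\nabla N]=0$. It follows that $\widehat{\nabla^2N}\,Z=\nabla_{\nabla N}Z$, and so
$$
\frac1{2N}\mu(\nabla^2N)=\frac{\langle\nabla N,\nabla\sigma\rangle}{4N\sigma}=-\beta|\nabla u|^2.
$$
Put $F=\Delta_hu-\beta|\nabla u|^2$, and note that $N^{-1}\Delta_hN=-\beta F$. From (2.20)–(2.22) and Lemma 2.3 we obtain
$$
u''\leq V(K)-Hu'-\frac12e^{-2u}+\frac12\mu({\rm Ric}^\top)+F,\tag{2.23}
$$
$$
H'=-|K|^2-{\rm Ric}(T,T)-\beta F.\tag{2.24}
$$

Add $\beta$ times (2.23) to (2.24). The term $F$, which contains all the spatial derivatives of $u$, cancels. This is the reason for the choice (2.17). Since $T$ is orthogonal to the orbits, (1.4) gives ${\rm Ric}(T,T)\geq\frac\beta2\mu({\rm Ric}^\top)$. With $\eta'=H+\beta u'$ we are left with
$$
\eta''\leq-\big(|K|^2-\beta V(K)\big)-\beta Hu'-\frac\beta2e^{-2u}.\tag{2.25}
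$$
Now apply Lemma 2.4 with $v=u'$. Inequalities (2.14) and (2.15) give, respectively,
$$
\eta''+\beta u'\eta'\leq-(2-\beta^2)u'^2-\frac\beta2e^{-2u},\tag{2.26}
$$
$$
\eta''+\beta u'\eta'\leq-(1-\beta)u'\eta'-\frac\beta2e^{-2u}.\tag{2.27}
$$
Derivatives with respect to $s$ are given by $\dot f=e^{\beta u}f'$, so that $\ddot\eta=e^{2\beta u}(\eta''+\beta u'\eta')$. Multiply (2.26) and (2.27) by $e^{2\beta u}$. Since $e^{2(\beta-1)u}=e^{2\xi}$ and $(2-\beta^2)\dot u^2\geq\dot\xi^2$, we obtain (2.2) and (2.3). $\blacksquare$

**Corollary 2.6:** *The volume bound (1.6) holds.*

*Proof of Corollary 2.6*: Each point of $I^+(\Sigma)$ is the endpoint of a longest $\tilde g$-geodesic from $\Sigma$. It therefore lies in $\Phi({\cal D})$ or is a critical value of $\Phi$. By Sard's theorem, $\Phi({\cal D})$ covers $I^+(\Sigma)$ up to a null set.

Let ${\rm d}A$ be the area element of $\Sigma$. By (2.19), the volume element of (2.18) is $NJ\,{\rm d}r\,{\rm d}A=e^\eta\,{\rm d}s\,{\rm d}A$. Hence
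$$
{\rm vol}\big(I^+(\Sigma)\big)\leq\int_\Sigma\int_0^{s_*(x)}e^\eta\,{\rm d}s\,{\rm d}A,\tag{2.28}
$$
where $[0,s_*(x))$ is the range of $s$ in ${\cal D}$ over $x$. At $s=0$ we have
$$
\xi=-(1-\beta)u,\qquad\eta=\beta u,\qquad\dot\eta=e^{\beta u}\Big(H+\frac\beta2\mu(K)\Big).
$$
These are bounded in terms of $n$, $\max_\Sigma|X_i|$ and $\max_\Sigma|K|$. By Proposition 2.5 and Theorem 2.1, the inner integral in (2.28) is at most $Ce^C$, uniformly in $x$. Reversing the time orientation gives the same bound for $I^-(\Sigma)$. $\blacksquare$

**Lemma 2.7:** *The lifetime of $(M,g)$ is finite.*

*Proof of Lemma 2.7*: All lengths and geodesics now refer to $g$. Take $\Sigma=\{\tau=0\}$. The slab $\{-1\leq\tau\leq0\}$ is compact, so the causal curves in it have length at most some $\ell<\infty$. For $x\in\Sigma$ put $\Omega_x=I^-(x)\cap\{\tau>-1\}$. The function $x\mapsto{\rm vol}(\Omega_x)$ is positive, and it is lower semicontinuous by Fatou's lemma. So it has a lower bound $v_0>0$ on $\Sigma$.

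Suppose that a future-directed timelike curve of length $L$ leads from $x\in\Sigma$ to a point $z$. Let $O$ be the orbit of $z$, a compact submanifold of a level set of $\tau$. Let ${\cal N}$ be the $n$-dimensional manifold of past-directed unit timelike normals to $O$, with a smooth positive measure ${\rm d}\nu$. Write the pull-back of the volume element under $(t,\nu)\mapsto\exp(t\nu)$ as ${\cal A}(t,\nu)\,{\rm d}t\,{\rm d}\nu$.

Let $c(\nu)$ be the supremum of the times up to which $t\mapsto\exp(t\nu)$ exists and realizes the time separation from $O$. It is measurable, by the continuity of $d$. On the set $0<t<c(\nu)$ there are no focal points. The exponential map is also injective there, because a broken timelike geodesic is never longest. Thus
$$
\int_{\cal N}\int_0^{c(\nu)}{\cal A}\,{\rm d}t\,{\rm d}\nu\leq{\rm vol}(M).\tag{2.29}
$$

The scalar product of a Killing field with the velocity of a geodesic is constant. Our geodesics therefore stay orthogonal to the orbits, and by (1.4) the Ricci curvature in their direction is non-negative. Equation (2.21) with $N=1$, together with $|K|^2\geq H^2/n$, shows that ${\cal A}^{1/n}$ is concave in $t$ on $(0,c(\nu))$. It is also positive, so ${\cal A}(t_1,\nu)\geq(t_1/t)^n{\cal A}(t,\nu)$ for $0<t_1<t<c(\nu)$. Integration in $t_1$ gives
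$$
{\cal A}(t,\nu)\leq\frac{n+1}t\int_0^{c(\nu)}{\cal A}(t_1,\nu)\,{\rm d}t_1\qquad{\rm for}\quad0<t<c(\nu).\tag{2.30}
$$

Every point of $\Omega_x$ has time separation at least $L$ from $O$. So it has the form $\exp(t\nu)$ with $L\leq t\leq c(\nu)$. The pairs with $t=c(\nu)$ form a null set. For each $\nu$, the times at which $\exp(t\nu)\in\Omega_x$ lie in an interval of length at most $\ell$. Hence (2.29) and (2.30) give
$$
v_0\leq{\rm vol}(\Omega_x)\leq\frac{(n+1)\ell}L\,{\rm vol}(M).
$$
By Corollary 2.6 this bounds $L$, independently of the curve. The same reasoning applies to the past of $\Sigma$. Every timelike curve can be extended so as to cross $\Sigma$, so the lifetime is finite. $\blacksquare$

Corollary 2.6 and Lemma 2.7 together establish Theorem 1.1. $\blacksquare$

*Proof of Corollary 1.2*: A compact, connected, non-abelian Lie group receives a non-trivial homomorphism from $SU(2)$. So we only have to verify (1.4) with some $\beta\geq\beta_n$. For unit vectors $e\perp T$, equation (1.1) gives
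$$
{\rm Ric}(T,T)=\frac{(n-2)\varrho+n\bar p}{n-1},\qquad{\rm Ric}(e,e)={\cal T}(e,e)+\frac{\varrho-n\bar p}{n-1}.\tag{2.31}
$$

In case (a), ${\rm Ric}(T,T)\geq\frac{n-2}{n-1}\varrho\geq0$ and ${\rm Ric}(e,e)\leq\frac n{n-1}\varrho$. Thus (1.4) holds with $\beta=(n-2)/n$. This exceeds $\beta_n=(n-2)/(n+2\sqrt{n-1})$.

In case (b), we have in any orthonormal basis of $T^\perp$
$$
{\rm Ric}_{11}=\tfrac12(\varrho+{\cal T}_{11}-{\cal T}_{22}-{\cal T}_{33})\leq2\varrho,\qquad{\rm Ric}_{11}+{\rm Ric}_{22}=\varrho-{\cal T}_{33}\leq2\varrho.
$$
On the other hand, ${\rm Ric}(T,T)\geq\frac12(1+3w_0)\varrho=(3-2\sqrt2)\varrho=\beta_3\varrho\geq0$.

In case (c), the Einstein equation of [12] reads ${\rm Ric}(Y,Y)=\frac12|\iota_Y{\cal F}|^2-\frac16g(Y,Y)|{\cal F}|^2$ for a four-form ${\cal F}$. Let ${\cal E}$ and ${\cal B}$ be the norms of its electric and magnetic parts relative to $T$. Then $|{\cal F}|^2={\cal B}^2-{\cal E}^2$, $|\iota_T{\cal F}|^2={\cal E}^2$, and $|\iota_e{\cal F}|^2\leq{\cal B}^2$. Therefore
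$$
{\rm Ric}(T,T)=\tfrac13{\cal E}^2+\tfrac16{\cal B}^2,\qquad{\rm Ric}(e,e)\leq\tfrac16{\cal E}^2+\tfrac13{\cal B}^2\leq2\,{\rm Ric}(T,T).
$$
So (1.4) holds with $\beta=\frac12=\beta_{10}$. $\blacksquare$

## III. PROOF OF THEOREM 1.3.

Now let $0\leq\beta<\beta_n$. We look for motions which are not turned back, but leave along an asymptotically straight line with $\xi\to-\infty$ and $\eta\to+\infty$. Such lines correspond to power laws in proper time $t$. If $e^u$ grows like $t^p$, then the force $e^{-2u}$ in (2.25) is negligible against the other terms, which are of order $t^{-2}$, precisely when $p>1$. We show that (1.4) leaves room for such exponents.

On $(t_0,\infty)\times\Sigma$, with $t_0\geq1$, let
$$
g=-{\rm d}t^2+t^{2p}(\omega_1^2+\omega_2^2)+t^{2q}(\omega_3^2+\dots+\omega_n^2),\qquad p>1>q>0.\tag{3.1}
$$
For $\Sigma=S^2\times{\mathbb T}^{n-2}$, the form $\omega_1^2+\omega_2^2$ is the unit round metric, and the other $\omega_i$ are the coordinate differentials of the torus. For $\Sigma=S^3\times{\mathbb T}^{n-3}$, the forms $\omega_1,\omega_2,\omega_3$ are left-invariant on $SU(2)$ and dual to a basis with brackets (1.3), and the others again belong to the torus. In both cases $g$ is globally hyperbolic and $SU(2)$ acts non-trivially by isometries. The volume and the lifetime are infinite.

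**Lemma 3.1:** *The Ricci tensor of (3.1) is diagonal in the associated orthonormal frame. With $b=2p+(n-2)q-1$, we have, as $t\to\infty$,*
$$
t^2{\rm Ric}_{00}=2p(1-p)+(n-2)q(1-q),\tag{3.2}
$$
$$
t^2{\rm Ric}_{ii}=pb+O(t^{2-2p})\quad(i=1,2),\qquad t^2{\rm Ric}_{ii}=qb+O(t^{2-2p})\quad(i\geq3).\tag{3.3}
$$

*Proof of Lemma 3.1*: The slices have $K=t^{-1}{\rm diag}(p,p,q,\dots,q)$ and $H=(b+1)/t$. In the first case $K$ is parallel. In the second it differs from a parallel tensor by a constant multiple of $\omega_3\otimes\omega_3$, and $\omega_3$ is dual to a Killing field of constant length. In both cases ${\rm div}\,K=0$ and ${\rm d}H=0$ on each slice, so ${\rm Ric}_{0i}=0$ by the Codazzi equation.

The Ricci tensor of the slices is diagonal with eigenvalues $O(t^{-2p})$. In the second case this follows from (2.13) and $q<p$. Now (3.2) and (3.3) are (2.21) and (2.20) with $N=1$. $\blacksquare$

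*Proof of Theorem 1.3*: Put $\kappa=\sqrt{n-1}$ and $q=1/(\kappa+1)$, so that $(n-2)q=\kappa-1$. As $p\downarrow1$ we have $b\to\kappa$, and the three leading constants in (3.2) and (3.3) tend to
$$
\beta_n\kappa,\qquad\kappa,\qquad q\kappa,
$$
respectively. Since $\beta<\beta_n$, we can first fix $p>1$ close to $1$, and then $t_0$ large, so that
$$
{\rm Ric}_{ii}>0\qquad{\rm and}\qquad{\rm Ric}_{00}>\beta\,{\rm Ric}_{ii}\qquad{\rm for}\quad1\leq i\leq n,\quad t>t_0.\tag{3.4}
$$
All diagonal entries are then positive, so ${\rm Ric}(T,T)\geq{\rm Ric}_{00}>0$ for every unit timelike $T$. This is the strong energy condition. The subspaces $\Pi$ in (1.4) are tangent to the slices, so ${\rm tr}_\Pi{\rm Ric}\leq2\max_{i\geq1}{\rm Ric}_{ii}$, and (1.4) follows from (3.4).

Finally, ${\cal T}$ is diagonal, and by (1.1),
$$
{\cal T}_{00}+{\cal T}_{ii}={\rm Ric}_{00}+{\rm Ric}_{ii}>0,\qquad{\cal T}_{00}-{\cal T}_{ii}=\sum_{j\geq1,\ j\neq i}{\rm Ric}_{jj}>0.
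$$
So the dominant energy condition holds as well. $\blacksquare$

*Remark:* For $n=3$, take instead $q=(\sqrt3-1)/2$. Letting first $t\to\infty$ and then $p\downarrow1$, Lemma 3.1 gives $t^2\varrho\to\sqrt3$ and $t^2(\varrho+3\bar p)\to2\sqrt3-3$ for the observer $\partial_t$. Hence $\bar p/\varrho\to(1-\sqrt3)/3$. Moreover, $3(\bar p-w\varrho)=(1-3w)\varrho+{\rm tr}_g{\cal T}$, and $\varrho$ is smallest for this observer. So for each $w<(1-\sqrt3)/3$ we obtain a universe which expands forever, has dominant energy, and satisfies $\bar p\geq w\varrho$ for all observers. This is the lower bound stated after Open Problem 1.5. $\square$
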